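\documentclass[oneside]{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\pd}{\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\HH}{\mathcal H}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{df}[theorem]{Definition}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Singular minimizing hypersurfaces in normed spaces]
{On singular area-minimizing hypersurfaces \\ in normed spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a hypersurface minimizing the Holmes--Thompson area in a
4-dimensional space with a smooth, quadratically convex norm can have a
singular point. The dimension is optimal. Our examples are cones over
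ruled tori arbitrarily close to the Clifford torus. We also show that the
cone over the Clifford torus itself, which is the standard singular
minimizer of anisotropic area in $\R^4$, does not minimize the
Holmes--Thompson area of any such norm.
\end{abstract}

\maketitle

\section{Introduction}

This paper determines the lowest dimension in which the Plateau problem
for the Holmes--Thompson area of hypersurfaces in a smooth normed space
can have a singular solution. By Theorem \ref{t-main}, this dimension is
four. In Euclidean spaces it is eight \cite{Simons,BDG}.

There is an obvious candidate for a singular minimizer in $\R^4$, namely
the quadratic cone over the Clifford torus. Theorem \ref{t-quadric} says
that it fails for every norm. Nevertheless, the cones that succeed can be
taken as close to it as one wishes. The quadratic cone is swept out by
planes joining corresponding lines of two pencils, and the correspondence
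is projective. We replace the correspondence by a non-projective one. It
is exactly the distortion of cross-ratios that prevents the singularity
from being resolved without an increase of area.

We turn to precise statements. A \textit{Minkowski norm} on $\R^n$ is a
norm which is $C^\infty$ away from the origin and whose square has
positive definite Hessian there. Let $B^*$ be the unit ball of the dual
norm. The \textit{Holmes--Thompson area} of a hypersurface $\Sigma$ is the
symplectic volume of its unit co-disc bundle divided by the volume
$\omega_{n-1}$ of the Euclidean unit ball in $\R^{n-1}$. In Euclidean
terms it equals
\begin{equation}
\label{e-area}
 \int_\Sigma \Phi(\nu)\,d\HH^{n-1},
\end{equation}
where $\nu$ is the unit normal and $\omega_{n-1}\Phi(\nu)$ is the volume
of the orthogonal projection of $B^*$ to $\nu^\perp$. See \cite{AT} for a
survey, and \cite{Berck,HS} for minimal submanifolds with respect to this
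area. We extend $\Phi$ to $\R^n$ by 1-homogeneity. It is an
\textit{elliptic integrand}, that is, it is itself a Minkowski norm.

For a set $E$ of locally finite perimeter, $P_\Phi(E;A)$ denotes the
integral \eqref{e-area} over the part of the reduced boundary $\pd^*E$
lying in $A$, and $\pd E$ denotes the closure of $\pd^*E$. We say that
$\pd E$ is \textit{minimizing} if $P_\Phi(E;B)\le P_\Phi(E';B)$ whenever
$B$ is an open ball and $E'$ coincides with $E$ outside a compact subset
of~$B$.

Almgren, Schoen and Simon \cite{ASS} proved that for every elliptic
integrand the singular set of a minimizing hypersurface has zero
$\HH^{n-3}$-measure. In particular it is empty if $n\le3$. Morgan
\cite{Morgan} found an elliptic integrand on $\R^4$ for which the cone
over the Clifford torus is minimizing. Mooney and Yang \cite{MY1} extended
this to cones over all products of two spheres, and these cones underlie
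the counterexamples to the anisotropic Bernstein problem in
\cite{MY2,QWW}. The integrands in these works are chosen freely. A
Holmes--Thompson integrand, on the other hand, has to be the support
function of a zonoid, which is a strong global restriction. As far as we
know, the literature contains no singular minimizer of the
Holmes--Thompson area of a Minkowski norm in any dimension $n\le 7$.

\begin{df}
Let $e(\theta)=(\cos\theta,\sin\theta)$, and let $\chi\colon\R\to\R$ be an
increasing diffeomorphism with $\chi(\theta+\pi)=\chi(\theta)+\pi$. The
\textit{ruled cone} defined by $\chi$ is
$$
 C_\chi=\{(r\,e(\chi(\theta)),\ \rho\,e(\theta)) : r,\rho,\theta\in\R\}
 \subset\R^2\times\R^2 .
$$
We call $\chi$ \textit{projective} if the induced map of
$\R P^1=\R/\pi\mathbb Z$ preserves cross-ratios.
\end{df}

The cone $C_\chi$ is smooth away from the origin and meets the unit sphere
in a torus, so the origin is an isolated singular point. If $\chi$ is the
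identity, then $C_\chi=\{(z,w):\det(z,w)=0\}$ is the cone over a Clifford
torus.

\begin{theorem}
\label{t-main}
Let $\chi$ be sufficiently $C^\infty$-close to the identity and not
projective. Then there is a Minkowski norm on $\R^4$ such that $C_\chi$
minimizes its Holmes--Thompson area. Moreover, in every ball centered at
the origin, $C_\chi$ is the only minimizer with its boundary values.
\end{theorem}

\begin{corollary}
\label{c-dim}
Hypersurfaces minimizing the Holmes--Thompson area are smooth in all
$n$-dimensional spaces with Minkowski norms if and only if $n\le3$. For
every $n\ge4$ there is such a space containing a minimizing hypersurface
whose singular set has dimension $n-4$.
\end{corollary}

The next theorem shows that the assumption that $\chi$ is not projective
cannot be dropped. It also shows that no choice of the integrand in
Morgan's example could yield Corollary \ref{c-dim}.

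\begin{theorem}
\label{t-quadric}
Let $Q$ be a quadratic form of signature $(2,2)$ on $\R^4$. Then there is
no Minkowski norm for which the cone $\{Q=0\}$ minimizes the
Holmes--Thompson area.
\end{theorem}

\begin{remark}
Even for general elliptic integrands, the only singular minimizing cones
in $\R^4$ that we have seen in the literature are linear images of
Morgan's. Theorem \ref{t-main} provides a family depending on an arbitrary
function of one variable.
\end{remark}

\begin{remark}
He and Shen \cite{HS} proved a Bernstein theorem for the Holmes--Thompson
area in 3-dimensional Minkowski spaces. In view of \cite{BDG,MY2}, one may
expect the cones $C_\chi$ to give rise to non-flat entire minimal graphs
in dimension~5. We do not prove this.
\end{remark}

Section \ref{sec-ruled} contains the proofs of Theorem \ref{t-main} and
Corollary \ref{c-dim}. Theorem \ref{t-quadric} is proved in Section
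\ref{sec-quadric}, which uses nothing from Section \ref{sec-ruled} except
the description of the integrands in \S\ref{ss-prelim}.

\section{Minimality of ruled cones}
\label{sec-ruled}

The proof of Theorem \ref{t-main} has three steps. We first find an
integrand $\Psi$, close to the Euclidean one, for which $C_\chi$ is
stationary. Since $C_\chi$ is invariant under separate dilations of the
two factors of $\R^2\times\R^2$, this yields a whole family of such
integrands $\Phi_\delta$. As $\delta\to0$, they degenerate to a functional
that only measures lengths of planar slices. Next we construct barriers
near the cone which work for all small $\delta$ simultaneously. They force
any minimizer to approach the cone at a definite rate. Finally we show
that, for the degenerate functional, a minimizer other than $C_\chi$ can
approach it at this rate only if $\chi$ is projective.

\subsection{Preliminaries and notation}
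\label{ss-prelim}

By a \textit{Crofton integrand} on $\R^n$ we mean a function of the form
\begin{equation}
\label{e-crofton}
 \Phi(\nu)=\int_{S^{n-1}}|\nu\cdot v|\,m(v)\,dv
\end{equation}
where $m$ is smooth, even and positive. Such a function is an elliptic
integrand. We need three classical facts, see \cite{AT,Schneider}.

(C1) The Holmes--Thompson integrands of Minkowski norms are precisely the
Crofton integrands. Indeed, Cauchy's projection formula gives
\eqref{e-crofton} with $m$ proportional to the reciprocal of the Gauss
curvature of $\pd B^*$. Conversely, by the solution of the Minkowski
problem \cite{CY}, every smooth even positive function on the sphere is
the Gauss curvature, as a function of the normal, of a smooth centrally
symmetric convex body.

(C2) The class of Crofton integrands is closed under addition and under
composition with invertible linear maps.

(C3) An even 1-homogeneous function which is sufficiently
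$C^\infty$-close to the Euclidean norm on the sphere is a Crofton
integrand. This holds because the map $m\mapsto\Phi$ is a topological
automorphism of the space of smooth even functions on the sphere.

\smallskip
For a smooth function $F$ with $\nabla F\ne0$ we write
$$
 H_\Phi[F]=\dv\nabla\Phi(\nabla F)=\tr\big(D^2\Phi(\nabla F)\,D^2F\big).
$$
On the hypersurface $\{F=0\}$ this is the $\Phi$-mean curvature; it
depends only on the hypersurface and its co-orientation. The hypersurface
is \textit{stationary} if this quantity vanishes on it.

Let $B_R$ be the open Euclidean ball of radius $R$ centered at $0$. We use
the following standard properties of minimizers of an elliptic integrand
$\Phi$, see \cite{ASS,DPM,SW}.

(M1) If $E$ minimizes in a ball of radius $s$ centered at a point of
$\pd E$, then both $E$ and its complement have volume at least $cs^n$ in
this ball, and the perimeter of $E$ there is at most $Cs^{n-1}$. The
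constants depend only on $n$ and on the upper and lower bounds for $\Phi$
on the unit sphere.

(M2) If $E_j$ minimize $P_{\Phi_j}$ in balls exhausting $\R^n$ and
$\Phi_j$ converge uniformly on the sphere to a norm $\Phi_0$, then a
subsequence of $E_j$ converges in $L^1_{loc}$ to a minimizer of
$P_{\Phi_0}$.

(M3) If $E$ minimizes near a point $x\in\pd E$, $F(x)=0$,
$\nabla F(x)\ne0$, and $F\le0$ on $\pd E$ near $x$, then
$H_\Phi[F](x)\le0$.

\smallskip
We fix $\chi$ as in the theorem and assume that $\frac12\le\chi'\le2$.
Points of $\R^4$ are written as $x=(z,w)$ and covectors as
$\nu=(\nu_z,\nu_w)$. Let $e^\perp(\theta)=e(\theta+\pi/2)$. Define angles
$\theta$ (for $w\ne0$) and $\tilde\theta$ (for $z\ne0$) by
$$
 w=|w|\,e(\theta),\qquad z=|z|\,e(\chi(\tilde\theta)),
$$
and put
\begin{equation}
\label{e-coordinates}
\begin{aligned}
 \xi_z&=e^\perp(\chi(\theta)), &\qquad
 y&=z\cdot\xi_z=|z|\sin(\chi(\tilde\theta)-\chi(\theta)), &\qquad
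 r&=z\cdot e(\chi(\theta)),\\
 \xi_w&=-e^\perp(\tilde\theta), &
 \tilde y&=w\cdot\xi_w=|w|\sin(\tilde\theta-\theta), &
 \tilde r&=w\cdot e(\tilde\theta).
\end{aligned}
\end{equation}
The vector $\xi_z$ depends only on $w$, and $\xi_w$ depends only on $z$.
The functions $y$ and $\tilde y$ have the same sign and vanish exactly on
$C_\chi$. Thus $C_\chi$ meets each plane $\{w=\mathrm{const}\ne0\}$ and
each plane $\{z=\mathrm{const}\ne0\}$ in a straight line.

Let $\lambda$ be a smooth function of $|z|/|w|$ with values in $[0,1]$,
equal to $1$ for $|z|\le|w|/2$ and to $0$ for $|z|\ge2|w|$. Define
$$
 U=\lambda\,|w|\,y+(1-\lambda)\,\chi'(\tilde\theta)\,|z|\,\tilde y ,
 \qquad E_\chi=\{U>0\}.
$$
The function $U$ is smooth on $\R^4\setminus\{0\}$ and 2-homogeneous, its
zero set is $C_\chi$, and $|U|$ is comparable to $|w||y|$ and to
$|z||\tilde y|$. By \eqref{e-coordinates}, the functions $|w|y$ and
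$\chi'(\tilde\theta)|z|\tilde y$ have equal differentials at the points of
$C_\chi$ where both are defined. Hence
\begin{equation}
\label{e-gradU}
 \nabla_zU=|w|\,\xi_z,\qquad \nabla_wU=\chi'(\tilde\theta)\,|z|\,\xi_w
 \qquad\text{on }C_\chi\setminus\{0\} .
\end{equation}
Observe also that $U(-x)=U(x)$ and $U\circ\sigma=-U$, where
$\sigma(z,w)=(-z,w)$.

\subsection{Choosing the integrand}

In the next lemma the surface is given and the norm is built for it, by
extending data prescribed on a Gauss image. Norms and integrands are
fitted to prescribed surfaces in this way in \cite{BI,MY1}, among other
places.

\begin{lemma}
\label{l-Psi}
If $\chi$ is sufficiently close to the identity, then there is a
$\sigma$-invariant Crofton integrand $\Psi$ such that $C_\chi\setminus\{0\}$
is $\Psi$-stationary and
$$
 \Psi(\nu_z,0)=|\nu_z|,\qquad \Psi(0,\nu_w)=|\nu_w| .
$$
\end{lemma}

\begin{proof}
Let $L=C_\chi\cap S^3$. For $x\in L$ let $\nu(x)=\nabla U/|\nabla U|$, and
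let $H(x)$ be the Euclidean mean curvature of the cone, that is, the
tangential divergence of $\nu$. If $\chi$ is the identity, then $H=0$ and
$\nu\colon L\to S^3$ is the restriction of a linear isometry. So for
$\chi$ close to the identity, $H$ is $C^\infty$-small and
$\Gamma=\nu(L)$ is an embedded torus. Differentiating the identity
$x\cdot\nu(x)=0$ shows that $x$ is a unit normal to $\Gamma$ in $S^3$ at
the point $\nu(x)$.

Fix an even cutoff function $\zeta$ on $\R$ with small support and equal
to $1$ near~$0$. Define a function $\varphi$ in a tubular neighborhood of
$\Gamma$ by
$$
 \varphi\big(\cos s\cdot\nu(x)+\sin s\cdot x\big)=-\tfrac12H(x)\,s\,\zeta(s),
$$
extend it by zero to $S^3$ and then by 1-homogeneity to $\R^4$. The
relations
$$
 \nu(-x)=-\nu(x),\quad H(-x)=H(x),\quad
 \nu(\sigma x)=-\sigma\nu(x),\quad H(\sigma x)=-H(x)
$$
imply that $\varphi$ is even and $\sigma$-invariant. By (C3),
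$\Psi=|\cdot|+\varphi$ is a Crofton integrand. It equals $1$ on $\Gamma$,
and $\Gamma$ contains the unit circles of both factors by
\eqref{e-gradU}.

For $x\in L$ we have $\nabla\Psi(\nu(x))=\nu(x)-\frac12H(x)x$. On a
3-dimensional cone, the tangential divergence of a field $\beta\,x/|x|$
with $0$-homogeneous $\beta$ is $2\beta/|x|$. Therefore the $\Psi$-mean
curvature, which is the tangential divergence of $\nabla\Psi(\nu)$, equals
$H-H=0$ on $L$.
\end{proof}

For $\delta\ge0$ define
$$
 \Phi_\delta=\Phi^z_\delta+\Phi^w_\delta,\qquad
 \Phi^z_\delta(\nu)=\Psi(\nu_z,\delta\nu_w),\qquad
 \Phi^w_\delta(\nu)=\Psi(\delta\nu_z,\nu_w).
$$
By (C1) and (C2), if $\delta>0$ then $\Phi_\delta$ is the Holmes--Thompson
integrand of a Minkowski norm. As $\delta\to0$, it converges to
$$
 \Phi_0(\nu)=|\nu_z|+|\nu_w| .
$$
For an invertible symmetric matrix $T$ one has
$H_{\Psi\circ T}[F](Tx)=H_\Psi[F\circ T](x)$. Since $C_\chi$ is preserved
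by multiplication of $z$ or of $w$ by any nonzero number, it is stationary
for each of $\Phi^z_\delta$ and $\Phi^w_\delta$. We will show that it
minimizes $P_{\Phi_\delta}$ for all small $\delta>0$.

Below, positive constants $c,C$ and the constants implied by $O(\cdot)$ do
not depend on $\delta$ or on the parameter $\ep$.

\subsection{Barriers}

\begin{lemma}
\label{l-barrier}
There are $\ep_0,\delta_0>0$ with the following property. For every
$\delta\in(0,\delta_0]$ there is a family of functions $\psi_\ep$,
$\ep>0$, on $\R^4\setminus\{0\}$, smooth in $x$ and $\ep$, such that

(i) $c|x|^{1/4}\le\psi_\ep(x)\le C\,(1+\ep|x|^{-7/4})\,|x|^{1/4}$;

(ii) if the function $F_\ep=U-\ep\psi_\ep$ vanishes at a point $x$ with
$\ep|x|^{-7/4}\le\ep_0$, then $\nabla F_\ep(x)\ne0$ and
$H_{\Phi_\delta}[F_\ep](x)>0$.
\end{lemma}

The point of the lemma is that $\ep_0$ does not depend on $\delta$. We
prove it in the next subsection. Here we derive the consequence that we
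need.

By a \textit{solution in $B_R$} we mean a set $E$ that minimizes
$P_{\Phi_\delta}(\,\cdot\,;\overline B_R)$ among all sets coinciding with
$E_\chi$ outside $B_R$. Solutions exist by the direct method. They have
the convex hull property
\begin{equation}
\label{e-hull}
 \pd E\cap\overline B_R\subset\operatorname{conv}(C_\chi\cap\pd B_R).
\end{equation}
Indeed, suppose that a hyperplane cuts from $B_R$ a cap whose spherical
boundary misses $C_\chi$. Adding this cap to $E$ or removing it from $E$,
according to the boundary values, strictly decreases the area unless it
changes nothing.

\begin{lemma}
\label{l-decay}
There are $\eta,C_1>0$ such that the following holds for all
$\delta\in(0,\delta_0]$ and all $R$. If $E$ is a solution in $B_R$ and
$|U|\le\eta|x|^2$ on $\pd E\cap\{|x|>1\}$, then $|U|\le C_1|x|^{1/4}$ on
$\pd E\cap\{|x|\ge1\}$.
\end{lemma}

\begin{proof}
Let $K=\pd E\cap\{|x|\ge1\}$. The function $U$ vanishes on $K$ outside a
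bounded set, so $F_\ep<0$ on $K$ for large $\ep$. Suppose that $F_\ep\ge0$
somewhere on $K$ for some $\ep>0$, and take the largest such $\ep$. Then
$F_\ep\le0$ on $K$, with equality at some point $x$.

If $|x|>1$, then $c\ep|x|^{1/4}\le U(x)\le\eta|x|^2$. For $\eta=c\ep_0$,
Lemma \ref{l-barrier} gives $H_{\Phi_\delta}[F_\ep](x)>0$. Since
$x\notin C_\chi$, the point $x$ lies in the open ball $B_R$ by
\eqref{e-hull}. This contradicts (M3). Hence $|x|=1$, and then $\ep\le C$.

Thus $F_{C+1}<0$ on $K$, which gives $U\le C_1|x|^{1/4}$ there. The
estimate for $-U$ follows by applying this to the complement of
$\sigma(E)$, which is also a solution.
\end{proof}

\subsection{Computations}

We prove Lemma \ref{l-barrier}. The difficulty is concentrated near the
planes $\{z=0\}$ and $\{w=0\}$, where the normal of the cone meets the
singular set of $\Phi_0$. At distance $|r|$ from such a plane, the mean
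curvature of our barrier contains a positive term of order $\ep/|r|$.
Since $\int dr/r$ diverges, this term can absorb the errors made in a
thin layer around the plane.

\subsubsection*{The construction}
Choose a smooth convex function $s$ on $[0,\infty)$ which is constant near
$0$ and satisfies $s(t)=t$ for $t\ge\frac12$ and $ts''(t)\le\frac1{20}$
for all $t$. This is possible because $\int_0 dt/t=\infty$. Define a
symmetric function $N(p,q)$ of $p,q\ge0$ by
$$
 N(p,q)=q\,(1+s(p/q))\qquad\text{for }p\le q .
$$
It equals $p+q$ near the diagonal and is a constant multiple of
$\max(p,q)$ near the axes. For $p\le q$ and $t=p/q$ we have
\begin{equation}
\label{e-N}
 N\le2q,\qquad N_q=1+s-ts'\ge1,\qquad
 0\le qN_{qq}\le pN_{pp}=ts''\le\tfrac1{20}.
\end{equation}
Let $G\ge0$ be an even smooth function on $\R$ with compact support, to be
specified below. Put
$$
 \ell=\delta+\ep|w|^{-7/4},\qquad \tilde\ell=\delta+\ep|z|^{-7/4},
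$$
$$
 \psi_\ep=N(|z|,|w|)^{1/4}
 \left(1+\lambda\,\ell\,G\Big(\frac r{\ell|w|}\Big)
 +(1-\lambda)\,\tilde\ell\,G\Big(\frac{\tilde r}{\tilde\ell|z|}\Big)\right).
$$
Property (i) is clear. We have $F_{t^{7/4}\ep}(tx)=t^2F_\ep(x)$ for
$t>0$. So it suffices to verify (ii) at points with $\max(|z|,|w|)=1$, for
small $\ep$ and $\delta$. Such a point of $\{F_\ep=0\}$ is at distance
$O(\ep)$ from the cone.

\subsubsection*{Points away from the two planes}
Fix any $r_0>0$ and assume that $|z|,|w|\ge r_0$. For small $\ep$ and
$\delta$, both terms containing $G$ vanish near our point. Thus
$F_\ep=U-\ep\psi$ where $\psi=N^{1/4}$. By \eqref{e-gradU}, both
components of $\nabla F_\ep$ are bounded away from zero. Hence the mean
curvature of $\{F_\ep=0\}$ depends smoothly on $\ep$ and $\delta$ up to
$\delta=0$. It vanishes for $\ep=0$.

For $\delta=0$ the mean curvature is the sum of the curvatures of the two
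planar slices $w=\mathrm{const}$ and $z=\mathrm{const}$. Write $p=|z|$ and
$q=|w|$. By \eqref{e-gradU}, to first order in $\ep$ these slices are the
graphs of $\ep\psi/q$ and of $\ep\psi/(\chi'p)$ over straight lines. The
lines are parametrized by $p$ and by $q$ respectively, and the
denominators are constant along them. Therefore
$$
 H_{\Phi_\delta}[F_\ep]
 =-\frac{\ep}{pq}\Big(p\psi_{pp}+\frac{q\psi_{qq}}{\chi'}\Big)
 +O(\ep^2+\ep\delta).
$$
The expression in parentheses equals $\frac14N^{-7/4}$ times
$$
 N\Big(pN_{pp}+\frac{qN_{qq}}{\chi'}\Big)
 -\frac34\Big(pN_p^2+\frac{qN_q^2}{\chi'}\Big)
 \le 2\cdot\frac3{20}-\frac34\cdot\frac12<0 .
$$
Here we used \eqref{e-N}, its counterpart for $p\ge q$, and
$\max(p,q)=1$. So (ii) holds in this region once $\ep$ and $\delta$ are
small, depending on $r_0$ and $G$.

\subsubsection*{Points near the two planes}
Now let $|w|=1$ and $|z|<r_0$, where $r_0$ is so small that $\lambda=1$
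and $N$ is a multiple of $|w|$ there. We may replace $F_\ep$ by
$F=F_\ep/|w|$, which has the form
\begin{equation}
\label{e-F}
 F=y-\ep a(\theta)|w|^{-3/4}-b,\qquad
 b=\ep a(\theta)|w|^{-3/4}\,\ell\,G\Big(\frac r{\ell|w|}\Big).
\end{equation}
Here $a$ is a positive constant. We allow it to be any fixed smooth
positive function, because then the argument also covers the neighborhood
of $\{w=0\}$. Indeed, the function $F_\ep/(\chi'(\tilde\theta)|z|)$ has
the form \eqref{e-F} there, with $z$ and $w$ interchanged, $\chi$ replaced
by $\chi^{-1}$, and the orientations of both planes reversed.

At our point $\ell=\ep+\delta$ and $y=O(\ep)$. Regarding $b$ as a function
of $r$ and $w$, we have
\begin{equation}
\label{e-b}
 |b|+|b_w|+|b_{ww}|=O(\ep\ell),\qquad |b_r|+|b_{rw}|=O(\ep),\qquad
 b_{rr}=\frac{\ep a}{\ell}\,G''(r/\ell).
\end{equation}
In the estimates that follow, the implied constants do not depend on
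$r_0$. They depend on $G$ only where $r/\ell$ lies in the support of $G$.
At such points $|z|=O(\ell)$.

We treat the two summands of $\Phi_\delta$ separately. Since
$|\nabla_zF|$ is close to $1$, the function $\Phi^z_\delta$ is smooth near
$\nabla F$, uniformly in $\delta$. Let $x_0$ be the point of the cone with
the same $r$ and $w$. By \eqref{e-b},
$$
 \nabla F=\nabla y(x_0)+O(\ep),\qquad
 D^2F=D^2y(x_0)-b_{rr}\nabla r\otimes\nabla r+O(\ep).
$$
The cone is $\Phi^z_\delta$-stationary, hence
\begin{equation}
\label{e-Hz}
 H_{\Phi^z_\delta}[F]=-A\,b_{rr}+O(\ep),\qquad
 A=D^2\Phi^z_\delta(\nabla F)[\nabla r,\nabla r].
\end{equation}
For $\ep=\delta=0$ we have $A=1$, since $\nabla_zr$ and $\nabla_zy$ are
orthonormal. So we may assume that $\frac12\le A\le2$.

For the second summand, let $T=\operatorname{diag}(\delta,\delta,1,1)$.
Then
$$
 H_{\Phi^w_\delta}[F]=\tr\big(D^2\Psi(P)\,S\big),\qquad
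 P=T\nabla F,\quad S=T\,D^2F\,T .
$$
Suppose first that $b=0$. Then our point is $w=e(\theta)$,
$z=r\,e(\chi(\theta))+\ep a\,\xi_z$, and
$$
 P=\big(\delta\,\xi_z,\ \tfrac34\ep a\,e(\theta)
 -(\chi'r+\ep a')\,e^\perp(\theta)\big).
$$
For fixed $\theta$, this is an injective linear function of
$(r,\ep,\delta)\in\R^3$. The matrix $S$ is linear in $(r,\ep,\delta)$ as
well. Indeed, $F$ is affine in $z$, so the $zz$-block of $S$ is zero, the
mixed block is $\delta\,D_w\xi_z$, and the $ww$-block is linear in $z$ and
$\ep$. Since $D^2\Psi$ is homogeneous of degree $-1$, the mean curvature
is a smooth, positively $0$-homogeneous function of
$(r,\ep,\delta)\in\R^3\setminus\{0\}$. It vanishes for $\ep=0$ by
stationarity. Hence it equals
$$
 \ep a\,k(\theta;r,\ep,\delta)
$$
where $k$ is smooth and positively homogeneous of degree $-1$.

Let us find $k$ for $\ep=\delta=0$. For $\delta=0$ the mean curvature in
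question is the curvature of the slice $z=\mathrm{const}$. To first order
in $\ep$, this slice is the graph of $\ep a|w|^{1/4}/(\chi'|r|)$ over a
line parametrized by $|w|$. Therefore
$$
 k(\theta;r,0,0)=\frac3{16\,\chi'|r|}>0 .
$$
By homogeneity, there are positive constants $k_0$, $K$ and $M$, which we
choose to serve both planes, such that
\begin{equation}
\label{e-k}
 k\ge-K/\ell\quad\text{for all $r$},\qquad
 k\ge k_0/|r|\quad\text{for $|r|\ge M\ell$}.
\end{equation}

Now we take $b$ into account. Where $r/\ell$ is in the support of $G$, we
have $|P|\ge c\ell$ and $|S|=O(\ell)$. At the same points,
$$
 T\nabla r=\big(\delta\,e(\chi(\theta)),\ \chi'y\,e^\perp(\theta)\big)=O(\ell),
 \qquad T\,D^2r\,T=O(\delta+|z|)=O(\ell).
$$
By \eqref{e-b} and the chain rule, the term $b$ changes each of $y$, $P$
and $S$ by $O(\ep\ell)$. Hence it changes $\tr(D^2\Psi(P)S)$ by $O(\ep)$.
Together with \eqref{e-Hz}, this gives
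\begin{equation}
\label{e-total}
 \frac{H_{\Phi_\delta}[F]}{\ep a}=k-\frac A\ell\,G''(r/\ell)+O(1).
\end{equation}

Choose $G$ so that
$$
 G''(t)\le-2K-2\quad\text{for }|t|\le M,\qquad
 G''(t)\le\frac{k_0}{4|t|}\quad\text{for }|t|\ge M .
$$
Such a function exists: since $\int^\infty dt/t=\infty$, the derivative
$G'$, which is negative for small $t>0$, can return to zero and stay
there, and it remains to add a constant to $G$. By \eqref{e-k},
$$
 k-\frac A\ell\,G''(r/\ell)\ge
 \begin{cases}
 1/\ell, & |r|\le M\ell,\\
 k_0/(2|r|), & |r|\ge M\ell .
 \end{cases}
$$
Where $r/\ell$ is in the support of $G$, this dominates the last term of
\eqref{e-total} once $\ell$ is small. At the remaining points it does so
once $r_0$ is small, because $|r|<r_0$. We fix such an $r_0$ and then
choose $\ep_0$ and $\delta_0$ small enough for both regions. Lemma
\ref{l-barrier} is proved.

\subsection{The degenerate integrand}

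The vector field $\xi=(\xi_z,\xi_w)$ is bounded, and it is continuous
outside a set of zero $\HH^3$-measure. It is divergence free in the sense
of distributions, since $\xi_z$ does not depend on $z$ and $\xi_w$ does
not depend on $w$. For a set $E$ with inner normal $\nu$, define its
\textit{excess} in a set $A$ by
$$
 X(E;A)=\int_{\pd^*E\cap A}\big(|\nu_z|-\xi_z\cdot\nu_z\big)
 +\big(|\nu_w|-\xi_w\cdot\nu_w\big)\,d\HH^3 .
$$
Both summands are nonnegative, and they vanish for $E_\chi$ by
\eqref{e-gradU}. By the divergence theorem, a compactly supported
modification of $E$ changes $X$ and $P_{\Phi_0}$ by the same amount. In
other words, $\xi$ calibrates the cone for $\Phi_0$.

We say that $E$ is \textit{asymptotic to the cone} if, up to a null set,
\begin{equation}
\label{e-asymptotic}
 E\triangle E_\chi\subset B_1\cup\{|U|\le C_1|x|^{1/4}\}.
\end{equation}

\begin{lemma}
\label{l-excess}
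If $E$ minimizes $P_{\Phi_0}$ in $\R^4$ and is asymptotic to the cone,
then $X(E;\R^4)=0$.
\end{lemma}

\begin{proof}
Let $g\ge0$ be a smooth function which vanishes on $B_1$ and equals
$2C_1|x|^{1/4}$ outside $B_2$. We claim that for small $\ep>0$ the sets
$A^\pm_\ep=\{U\pm\ep g>0\}$ satisfy
\begin{equation}
\label{e-cutoff}
 X(A_\ep^\pm;B_3)\le C\ep^2\log(1/\ep).
\end{equation}
Let $F=U\pm\ep g$, and let $(z,w)\in B_3\setminus B_1$ be a zero of $F$.
Since $U$ vanishes on $\{z=0\}$, its derivatives in $w$ are $O(|z|)$.
Hence $\nabla_wF=O(\ep)$ if $|z|=O(\ep)$. If $|z|$ exceeds a large
multiple of $\ep$, then there is a point $(z,w_0)\in C_\chi$ with
$|w-w_0|=|\tilde y|=O(\ep/|z|)$. In this case \eqref{e-gradU} gives
$$
 \nabla_wF=\nabla_wU(z,w_0)+O(\ep)=\chi'|z|\,\xi_w+O(\ep).
$$
In both cases $|\nu_w|-\xi_w\cdot\nu_w\le C\ep^2/(\ep+|z|)$. The part of
our hypersurface where $|z|\le t$ has area $O(t)$, so the integral of this
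bound is $O(\ep^2\log(1/\ep))$. The other summand of $X$ is estimated in
the same way, and \eqref{e-cutoff} follows.

For large $R$ let $\ep=R^{-7/4}$, and let $A^\pm$ be the image of
$A^\pm_\ep$ under dilation by $R$. The set $E'=(E\cap A^+)\cup A^-$
coincides with $E_\chi$ in $B_R$. By \eqref{e-asymptotic}, it coincides
with $E$ outside $B_{2R}$. Almost every point of its reduced boundary lies
on the reduced boundary of $E$, $A^+$ or $A^-$, with the same normal.
Hence, by minimality,
$$
 X(E;B_{3R})\le X(E';B_{3R})
 \le X(E;B_{3R}\setminus B_R)+X(A^+;B_{3R})+X(A^-;B_{3R}).
$$
Now \eqref{e-cutoff} yields $X(E;B_R)\le CR^{3}\cdot R^{-7/2}\log R$,
which tends to zero as $R\to\infty$.
\end{proof}

The following lemma is the only place where we use that $\chi$ is not
projective. For the quadratic cone it is false, as the sets
$\{\det(w,z)>\mathrm{const}\}$ show.

\begin{lemma}
\label{l-rigidity}
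If $E$ is asymptotic to the cone and $X(E;\R^4)=0$, then $E=E_\chi$ up to
a null set.
\end{lemma}

\begin{proof}
Throughout the proof, sets are identified if they differ by null sets.
Since the excess vanishes, $\nu_z$ is a nonnegative multiple of $\xi_z$
almost everywhere on $\pd^*E$. Hence for almost every $w$ the slice of $E$
is a half-plane with inner normal $\xi_z$, or the whole plane, or empty.
The same applies to the other family of slices. Thus
$$
 E=\{y>f(w)\}=\{\tilde y>\tilde f(z)\}
$$
for some measurable functions $f,\tilde f$ with values in
$[-\infty,\infty]$. For angles $\alpha$ and $\beta$ define subsets of
$\R^2$ by
$$
 D_\alpha=\{(s,t):\exp s\le f(\exp t\cdot e(\alpha))\},\qquad
 \tilde D_\beta=\{(s,t):\exp t\le\tilde f(\exp s\cdot e(\chi(\beta)))\}.
$$
The set $E_\chi$ consists of the points
$$
 z=\exp s\cdot e(\chi(\beta)),\quad w=\exp t\cdot e(\alpha),
 \qquad 0<\beta-\alpha<\pi .
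$$
At such a point, $y=\exp s\cdot\sin(\chi(\beta)-\chi(\alpha))$ and
$\tilde y=\exp t\cdot\sin(\beta-\alpha)$. Comparing the two descriptions
of the complement of $E$, we get for almost all these pairs
$(\alpha,\beta)$
\begin{equation}
\label{e-translate}
\begin{gathered}
 D_\alpha=\tilde D_\beta+v(\alpha,\beta),\\
 v(\alpha,\beta)=\big(\log\sin(\chi(\beta)-\chi(\alpha)),\
 -\log\sin(\beta-\alpha)\big).
\end{gathered}
\end{equation}
By Fubini's theorem and connectedness, almost all the sets $D_\alpha$ and
$\tilde D_\beta$ are translates of a single set $D$.

Suppose that $E_\chi\setminus E$ has positive measure, so that $D$ is not
empty. By \eqref{e-asymptotic}, $D$ is not the whole plane. The sets
$D_\alpha$ are closed under decreasing $s$, and the sets $\tilde D_\beta$
under decreasing $t$. Hence $D-u\subset D$ for every vector $u$ with
nonnegative coordinates.

Let $\Lambda\subset\R^2$ be the closed group of translations preserving
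$D$. It contains no vector $v$ with both coordinates positive. Otherwise,
for every $u\in\R^2$ and a large integer $j$ we would have
$D+u=D-(jv-u)\subset D$, which is impossible. Any two linearly independent
vectors generate a lattice containing a vector with positive coordinates.
Therefore $\Lambda$ is contained in a line.

Let $\alpha_2<\alpha_1<\beta_1<\beta_2<\alpha_2+\pi$. Applying
\eqref{e-translate} four times, we see that
$$
 v(\alpha_1,\beta_1)+v(\alpha_2,\beta_2)
 -v(\alpha_1,\beta_2)-v(\alpha_2,\beta_1)\in\Lambda
$$
for almost all such quadruples, and then for all of them by continuity.
This vector equals $(\log\kappa_\chi,-\log\kappa)$, where
$$
 \kappa=\frac{\sin(\beta_1-\alpha_1)\sin(\beta_2-\alpha_2)}
 {\sin(\beta_2-\alpha_1)\sin(\beta_1-\alpha_2)}
$$
is the cross-ratio of the four directions and $\kappa_\chi$ is the
cross-ratio of their images under $\chi$. Since these vectors lie on one
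line, $\log\kappa_\chi/\log\kappa$ is constant. Letting
$\beta_1\to\alpha_1$ shows that the constant is $1$. Thus $\chi$ preserves
cross-ratios, contrary to our assumption.

We conclude that $E_\chi\subset E$. The complement of $\sigma(E)$ also
satisfies the hypotheses of the lemma, and this gives the opposite
inclusion.
\end{proof}

\subsection{Passing to the limit}

\begin{proof}[Proof of Theorem \ref{t-main}]
It suffices to show that, for all sufficiently small $\delta>0$, the set
$E_\chi$ is the only solution in every ball $B_R$. Suppose on the contrary
that there are $\delta_j\to0$ and corresponding solutions $E_j\ne E_\chi$
in balls $B_{R_j}$.

Each $\pd E_j$ contains a point where $|U|>\eta|x|^2$. Indeed, otherwise
Lemma \ref{l-decay} applies to all dilates of $E_j$. It gives
$|U|\le C_1t^{7/4}|x|^{1/4}$ on $\pd E_j\cap\{|x|\ge t\}$ for every $t>0$.
Then $\pd E_j\subset C_\chi$, and hence $E_j=E_\chi$.

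Among the points of $\pd E_j$ with $|U|\ge\eta|x|^2$, let $x_j$ be one
farthest from the origin. After a dilation we may assume that $|x_j|=1$.
Now Lemma \ref{l-decay} applies to $E_j$. Every point of the open set
$\{|x|>1,\ |U|>C_1|x|^{1/4}\}$ is joined to infinity by a ray inside this
set, and $\pd E_j$ does not meet this set. So $E_j$ satisfies
\eqref{e-asymptotic}.

The distance from $x_j$ to the cone is bounded below. By \eqref{e-hull},
so is $R_j-1$. Therefore (M1) shows that the volume of
$(E_j\triangle E_\chi)\cap B_2$ is bounded below. A subsequence of $E_j$
converges in $L^1_{loc}$ to a set $E$. This set is asymptotic to the cone
and differs from $E_\chi$ by a set of positive measure.

Passing to a further subsequence, we may assume that $R_j$ either tend to
infinity or are bounded. In the first case $E$ minimizes $P_{\Phi_0}$ by
(M2), and its excess vanishes by Lemma \ref{l-excess}. In the second case
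$E$ is a compactly supported modification of $E_\chi$. By lower
semicontinuity, $P_{\Phi_0}(E;B)\le P_{\Phi_0}(E_\chi;B)$ for a large ball
$B$, so the excess vanishes again. Either way we get a contradiction with
Lemma \ref{l-rigidity}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c-dim}]
Smoothness for $n\le3$ is proved in \cite{ASS}, and the case $n=4$ is
Theorem \ref{t-main}. Let $n>4$, and let $\Phi$ be a Crofton integrand on
$\R^4$ for which $C_\chi$ is minimizing. We can write
$\Phi(\nu)=\int_{\R^4}|\nu\cdot x|\,p(x)\,dx$ where $p$ is a positive
even Schwartz function, for instance the sum of a small multiple of a
Gaussian and a suitable function supported in an annulus. Let $\gamma$ be
the standard Gaussian density on $\R^{n-4}$, and put
$$
 \bar\Phi(\nu,\nu')=\int_{\R^4\times\R^{n-4}}
 |\nu\cdot x+\nu'\cdot x'|\,p(x)\gamma(x')\,dx\,dx' .
$$
Integration in polar coordinates shows that $\bar\Phi$ is a Crofton
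integrand on $\R^n$. By Jensen's inequality,
$\bar\Phi(\nu,\nu')\ge\Phi(\nu)$, with equality for $\nu'=0$. Hence the
$\bar\Phi$-area of a boundary is at least the integral of the
$\Phi$-areas of its slices $x'=\mathrm{const}$, with equality for
cylinders. Thus $C_\chi\times\R^{n-4}$ is minimizing.
\end{proof}

\section{Quadratic cones}
\label{sec-quadric}

Here we prove Theorem \ref{t-quadric}. We resolve the singularity in the
two possible ways and count intersections with lines. For almost every
direction, the two resolutions together meet fewer lines than two copies
of the cone do.

By (C1) and (C2), we may assume that $Q=x_1^2+x_2^2-x_3^2-x_4^2$ and that
$\Phi$ is given by \eqref{e-crofton}. Fix a smooth function $\zeta$ with
compact support in $B_1$ and equal to $1$ on $B_{1/2}$. For small $|t|$
let $E_t=\{Q<t\zeta\}$. For a unit vector $v$ define
$$
 p_v(t)=\int_{\pd E_t\cap B_2}|\nu\cdot v|\,d\HH^3,
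$$
and for $t>0$ put $\Delta_v(t)=p_v(t)+p_v(-t)-2p_v(0)$.

\begin{lemma}
\label{l-lines}
If $Q(v)\ne0$, then $t^{-3/2}\Delta_v(t)$ has a negative limit as
$t\to+0$.
\end{lemma}

\begin{proof}
Replacing $Q$ by $-Q$ does not change $\Delta_v$, so let $Q(v)>0$. Let
$\Pi$ be the $Q$-orthogonal complement of $v$. It has linear coordinates
in which $Q|_\Pi=s_0^2-s_1^2-s_2^2$. By the area formula, $p_v(t)-p_v(0)$
is a positive multiple of the integral over $x\in\Pi$ of the change in the
number of zeros of the function
$$
 \tau\mapsto Q(v)\tau^2+Q(x)-t\zeta(x+\tau v).
$$
For small $|t|$ this function is uniformly convex. Its minimum
$\mu_t(x)$ is smooth in $(x,t)$. It equals $Q(x)-t$ for $x$ near the
origin, and it equals $Q(x)$ if $t=0$ or $|x|$ is large. There are two
zeros if $\mu_t(x)<0$ and none if $\mu_t(x)>0$. Hence
$$
 \Delta_v(t)=-c_v\big(V(t)+V(-t)-2V(0)\big),
$$
where $c_v>0$ and $V(t)$ is the volume of $\{\mu_t>0,\ |s_0|\le L\}$ for a
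large fixed $L$.

Fix a small $c>0$. If $|s_0|\le c$ and $|t|$ is small, then the section ofthis set at height $s_0$ is a disc of area $\pi(s_0^2-t)_+$. The volume of
the part where $c\le|s_0|\le L$ is a smooth function of $t$. Therefore
$$
 V(t)+V(-t)-2V(0)=\pi\int_\R(t-s_0^2)_+\,ds_0+O(t^2)
 =\frac{4\pi}3\,t^{3/2}+O(t^2). \qedhere
$$
\end{proof}

\begin{lemma}
\label{l-uniform}
There is a constant $C$ such that $\Delta_v(t)\le Ct^{3/2}$ for all small
$t>0$ and all unit vectors $v$.
\end{lemma}

\begin{proof}
Outside a ball of radius $O(\sqrt t)$, the hypersurfaces $\pd E_{\pm t}$
are normal graphs over the cone. The parts inside the ball have area
$O(t^{3/2})$. Let $x$ be a point of the cone outside the ball, and let
$\tau=t/|x|^2$. Rescaling to $|x|=1$ and applying the implicit function
theorem, we see that the vector area elements of the two graphs over $x$
are $\nu\pm a+O(\tau^2)$. Here $\nu$ is the unit normal of the cone and
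$|a|\le C\tau$. The resulting contribution to $\Delta_v(t)$, per unit area
of the cone, is at most
$$
 C\tau\,\mathbf 1_{\{|\nu\cdot v|\le C\tau\}}+C\tau^2 .
$$

On the Clifford torus, in suitable angular coordinates,
$\nu\cdot v=A\cos\alpha+B\cos\beta$ where $A\ge B\ge0$ and
$A^2+B^2=\frac12$. The set $\{|\nu\cdot v|\le s\}$ has measure
$O(s^{2/3})$, uniformly in $v$. Indeed, if $B\le A/2$, then its measure is
$O(s)$ by transversality. If $B\ge A/2$, then the distributions of the two
summands have densities bounded in $L^{3/2}$, so the density of their sum
is bounded in $L^3$ by Young's inequality. Consequently
$$
 \Delta_v(t)\le Ct^{3/2}+C\int_{\sqrt t}^\infty(t/\rho^2)^{5/3}\rho^2\,d\rho
 =O(t^{3/2}). \qedhere
$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-quadric}]
By \eqref{e-crofton},
$$
 P_\Phi(E_t;B_2)+P_\Phi(E_{-t};B_2)-2P_\Phi(E_0;B_2)
 =\int_{S^3}\Delta_v(t)\,m(v)\,dv .
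$$
Divide by $t^{3/2}$ and let $t\to+0$. Lemmas \ref{l-lines} and
\ref{l-uniform}, together with Fatou's lemma, show that the upper limit is
negative. So for small $t>0$ one of the sets $E_t$, $E_{-t}$ has smaller
area in $B_2$ than $E_0$. Both coincide with $E_0$ outside $B_1$, and
hence the cone $\pd E_0=\{Q=0\}$ is not minimizing.
\end{proof}

\end{document}
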